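\documentclass[a4paper]{article}

\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}} \newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}} \newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}} \newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}} \newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{H\"older continuity of the action potential, and the dimension
of the set of weak KAM solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

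\section{Introduction and results}
\label{intro}

Aubry--Mather theory attaches to each cohomology class of the configuration space
a collection of functions: weak KAM solutions, barriers, and the action potential.
The study of their dependence on the class starts with Mather's modulus of
continuity for the Peierls barrier of a twist map \cite{M1}. It became a basic tool
through the work of Cheng and Yan on Arnold diffusion \cite{CY}, where uncountably
many barrier functions have to be made nondegenerate by a single perturbation. This
is possible because they admit a H\"older parametrization, and therefore form a
subset of \emph{finite dimension} in the space of continuous functions (see
\cite{B3} for a survey).

H\"older parametrizations are known for twist maps \cite{Zha}, and for Aubry sets on
a normally hyperbolic cylinder carrying a twist map \cite{CY,Zho,BKZ}. Cheng and Xue
\cite{CX} found one for all elementary weak KAM solutions of a supercritical energy
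level over $\T^2$. Each of these results relies on an ordering of minimizers which
exists only in low dimension. This leaves open whether weak KAM solutions form a
finite dimensional set when the number of degrees of freedom is arbitrary.

We show that the answer is \emph{yes for almost every potential, and no in general}.
For almost every $C^r$ potential on any closed manifold, Ma\~n\'e's action potential
is H\"older continuous in the cohomology class. No class has to be excluded, and no
assumption is made on the dynamics. Finite dimensionality follows. On the other
hand, we construct smooth Riemannian tori whose weak KAM solutions form a set of
infinite Hausdorff dimension.

\subsection{Setting and notation}
\label{prelim}

Let $X$ be a closed connected manifold of dimension $n$ with first Betti number $b$,
endowed with an auxiliary Riemannian metric. Let $H:T^*X\to\R$ be a \emph{Tonelli
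Hamiltonian}, that is, a superlinear $C^2$ function whose fiberwise Hessian is
positive definite, and let $L$ be its Lagrangian. We fix a norm on $H^1(X,\R)$ and
smooth closed 1--forms $\eta_c$ which represent $c\in H^1(X,\R)$ and are linear in
$c$. The symbol $\|\cdot\|$ stands for the uniform norm.

Given a potential $V\in C^2(X)$, there is a unique number $\alpha(c)$ for which
\begin{equation}
\label{hj}
H(x,\eta_c(x)+du(x))+V(x)=\alpha(c)
\end{equation}
has viscosity solutions. These are the (negative) \emph{weak KAM solutions} of the
class $c$. For $K\subset H^1(X,\R)$ we write $\cS(K)\subset C^0(X)$ for the set of
all weak KAM solutions of all classes in $K$, normalized by $\min u=0$.

The \emph{action} of an absolutely continuous curve $\gamma:[0,T]\to X$ is
$$ A_c(\gamma):=\int_0^T\big(L(\gamma,\dot\gamma)-\eta_c(\dot\gamma)-V(\gamma)
+\alpha(c)\big)\,dt. $$
For $\delta\geq0$ put
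$$ \Phi_c^\delta(x,y):=\inf\{A_c(\gamma)+\delta T \mid T>0,\ \gamma(0)=x,\
\gamma(T)=y\}. $$
The function $\Phi_c:=\Phi_c^0$ is Ma\~n\'e's \emph{action potential}. If the
infimum over $T$ in its definition is replaced by the lower limit as $T\to\infty$,
one obtains the \emph{Peierls barrier} $h_c$.

Barrier functions are often needed on a finite connected cover $\hat X\to X$. We
then lift $H$, $V$, $\eta_c$ and the metric, and keep the same notation; the class
$c$ still ranges over $H^1(X,\R)$. Passing to a finite cover does not change
$\alpha(c)$.

A Borel set $\cG\subset C^r(X)$ is \emph{prevalent} \cite{HSY} if there is a
compactly supported probability measure on $C^r(X)$ which gives full measure to each
translate of $\cG$. Prevalent sets are dense.

\subsection{Typical potentials}
\label{typical}

\begin{thm}
\label{holder}
Let $H$ be a Tonelli Hamiltonian and $r\geq2$ an integer. There is a prevalent set
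$\cG\subset C^r(X)$ with the following property. Let $V\in\cG$, let
$K\subset H^1(X,\R)$ be compact, and let
$$ 0<\theta<\frac{1}{r+2n+1}. $$
Then, on $X$ and on each of its finite covers, there is a constant $C$ such that
\begin{equation}
\label{main}
\|\Phi_c^\delta-\Phi_c\|\leq C\delta^\theta \quad\text{and}\quad
\|\Phi_c-\Phi_{c'}\|\leq C|c-c'|^\theta
\end{equation}
for all $c,c'\in K$ and $0\leq\delta\leq1$.
\end{thm}

The proof occupies Section~\ref{proofholder}. It is important that the theorem
speaks about the action potential, since solutions and Peierls barriers may jump.

\begin{ex}
On $T^*\T^2$, take $H=\frac12|p|^2+\cos4\pi x_1+p_2\cos2\pi x_1$ and $c=(0,s)$ with
$s\neq0$ small. The Aubry set is the circle $\{x_1=0\}$ for $s>0$ and the circle
$\{x_1=1/2\}$ for $s<0$. The normalized solution is unique. It vanishes on that
circle and stays bounded away from zero on the other one, so it has a jump at $s=0$.
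\end{ex}

Such jumps do not affect the dimension.

\begin{thm}
\label{finite}
Let $H$, $r$ and $\cG$ be as above, and consider a cover of $X$ of degree
$d\geq1$. There is a number $D=D(n,b,r,d)$ for which the following holds.
\begin{enumerate}
\item If $V\in\cG$ and $K$ is compact, then $\cS(K)$ and $\{h_c\mid c\in K\}$ have
upper box dimension less than $D$ with respect to the uniform norm.
\item For all $V$ in a subset of $C^r(X)$ which is both prevalent and residual, the
set $\cS(H^1(X,\R))$ has Hausdorff dimension at most $D$.
\end{enumerate}
\end{thm}

A second application concerns the Aubry sets $\tilde\cA_c\subset T^*X$. By Mather's
graph theorem, each of them is a Lipschitz graph over its projection. For almost
every potential, the graphs belonging to different classes fit together.

\begin{cor}
\label{graph}
Let $V$, $K$ and $\theta$ be as in Theorem~\ref{holder}. There is a constant $C$
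such that
$$ \dist\big((x,p),(x',p')\big)\leq C\big(\dist(x,x')+|c-c'|^{\theta/2}\big) $$
whenever $c,c'\in K$, $(x,p)\in\tilde\cA_c$ and $(x',p')\in\tilde\cA_{c'}$.
\end{cor}

Both statements are proved in Section~\ref{appl}.

Let us compare them with what is known in arbitrary dimension. Bernard and Contreras
\cite{BC} showed that, for a generic potential, no class has more than $b+1$ ergodic
minimizing measures, and Bernard \cite{B2} proved a prevalent version. Finiteness of
the number of static classes implies upper semicontinuity of the Aubry set
\cite{B1}. These results give no modulus of continuity. H\"older estimates for
minimizing measures are available at a Diophantine KAM torus \cite{SZZ}. Our
Proposition~\ref{few} and Lemma~\ref{bands} can be read as quantitative counterparts
of \cite{BC,B2} and \cite{B1}, respectively.

\subsection{Infinite dimensional families of solutions}
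\label{counter}

The theorem of Cheng and Xue requires no genericity. In higher dimension, however,
the exceptional set in Theorems~\ref{holder} and~\ref{finite} cannot be removed, not
even for nearly integrable geodesic flows.

\begin{thm}
\label{infinite}
Let $n\geq8$. Every $C^\infty$--neighborhood of the standard flat metric on $\T^n$
contains a smooth Riemannian metric $g$ with the following property. For
$H=\frac12|p|_g^2$ and $V=0$, there is a Cantor set $K\subset\{\alpha=1/2\}$ of
positive Hausdorff dimension and diameter less than $1$ such that each $c\in K$ has
exactly one normalized weak KAM solution $u_c$, and
\begin{equation}
\label{apart}
\|u_c-u_{c'}\|\geq\exp\Big(-2\sqrt{\log(1/|c-c'|)}\Big)
\end{equation}
for all distinct $c,c'\in K$. In particular, $\cS(K)$ has infinite Hausdorff
dimension.
\end{thm}

Hence these solutions, which belong to a single energy level, admit no H\"older
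parametrization by a subset of any Euclidean space.

\begin{rem}
The proof, given in Section~\ref{example}, shows that $u_c=\Phi_c(o,\cdot)$ for a
point $o$ independent of $c$. So \eqref{main} fails for every $\theta>0$. It also
shows that $u_c$ remains the only solution on each finite cover. Thus the phenomenon
is not caused by mixing the solutions attached to different static classes.
\end{rem}

\section{Some facts from weak KAM theory}
\label{facts}

We collect the standard material used below; proofs can be found in
\cite{CI,F,Co}. Everything applies to $X$ and to its finite covers. The class $c$
varies in a compact set $K$.

\subsection{The action potential}

In this subsection, constants are uniform when $V$ ranges over a set which is
bounded in the uniform norm. The number $\alpha(c)$ is a Lipschitz function of
$(c,V)$, again for the uniform norm. The function $\Phi_c^\delta$ obeys the triangle
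inequality, and there is a constant $C_0\geq1$ with
\begin{equation}
\label{lip}
|\Phi_c^\delta(x,y)|\leq C_0\dist(x,y)\qquad(0\leq\delta\leq1).
\end{equation}
Consequently, $\Phi_c^\delta$ is $C_0$--Lipschitz in each variable, and the actions
of all curves have a common lower bound.

Furthermore, $\Phi_c^\delta(x,\cdot)$ is the largest Lipschitz function $u$ with
$u(x)=0$ and
$$ H(\cdot,\eta_c+du)+V\leq\alpha(c)+\delta\quad\text{almost everywhere.} $$
Lipschitz functions satisfying this inequality with $\delta=0$ are called
\emph{critical subsolutions}. Testing with $u=\Phi_{c'}(x,\cdot)$, we find a
constant $C_1$ such that
\begin{equation}
\label{compare}
\Phi_{c'}\leq\Phi_c^{\delta}\quad\text{for }\delta=C_1|c-c'|.
\end{equation}

By superlinearity, curves of duration $T\geq1$ and action at most $R$ have length at
most $C(R)\,T$. Tonelli's theorem says that a sequence of curves of fixed duration
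and bounded action has a uniformly convergent subsequence, and that the action is
lower semicontinuous along it. Here $c$ and $V$ may converge along the sequence as
well.

\subsection{Static classes}

The projected Aubry set $\cA_c=\{x\mid h_c(x,x)=0\}$ is nonempty. The equivalence
relation $\Phi_c(x,y)+\Phi_c(y,x)=0$ divides it into compact \emph{static classes}.
Each static class contains a curve defined on $\R$, all of whose arcs realize the
action potential between their endpoints. If the points $a_1,\dots,a_M\in\cA_c$
represent all static classes, then
\begin{equation}
\label{repr}
u=\min_i\big(u(a_i)+\Phi_c(a_i,\cdot)\big),\qquad
h_c(x,y)=\min_i\big(\Phi_c(x,a_i)+\Phi_c(a_i,y)\big)
\end{equation}
for every weak KAM solution $u$.

Let $(x,p)\in\tilde\cA_c$. Then $H(x,p)+V(x)=\alpha(c)$, and every critical
subsolution satisfies
\begin{equation}
\label{taylor}
|u(y)-u(x)-(p-\eta_c(x))\cdot(y-x)|\leq C|y-x|^2
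\end{equation}
in the charts of a fixed finite atlas, with $C$ depending only on $H$, $V$ and $K$.

Finally, weak KAM solutions are equi--Lipschitz and stable under uniform limits.
Hence $\cS(K)$ is compact and depends upper semicontinuously on $V$.

\section{Competing curves and H\"older continuity}
\label{proofholder}

The difference $\Phi_c^\delta-\Phi_c$ measures how much is lost when curves are not
allowed to take a time much longer than $1/\delta$. We first show that a substantial
loss produces many long, almost minimizing curves which stay away from each other.
Then we show that a random potential does not have such curves.

\begin{defn}
An \emph{$(M,\epsilon,T,R)$--family} for $(V,c)$ consists of $M$ curves of duration
$T$ and action $A_c\leq R$ whose images are at mutual distance at least $\epsilon$.
\end{defn}

\subsection{Level sets of an approximate Lyapunov function}

Along a curve calibrated by a critical subsolution, any other critical subsolution
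can only decrease relative to the first one. This monotonicity underlies the
rigidity results of \cite{PPS} and the Conley decomposition in \cite{B1}. We need an
approximate version of it. Fix a finite cover $\hat X$, and a number
$R\geq C_0\operatorname{diam}\hat X+1$.

\begin{lemma}
\label{bands}
Suppose that $0<\delta\leq1$ and $\|\Phi_c^\delta-\Phi_c\|>\Delta>0$. Then, for
every $M\geq1$, there is an $(M,\epsilon,T,R)$--family for $(V,c)$ with
$$ \epsilon=\frac{\Delta}{4MC_0},\qquad T=\frac{\Delta}{4M\delta}. $$
\end{lemma}

\begin{proof}
Since $\Phi_c^\delta\geq\Phi_c$, we can choose $x,y\in\hat X$ so that the
$2C_0$--Lipschitz function
$$ w:=\Phi_c^\delta(x,\cdot)-\Phi_c(x,\cdot) $$
satisfies $w(x)=0$ and $w(y)>\Delta$. Put $h=\Delta/(2M)$, and take a curve $\gamma$
from $x$ to $y$ with $A_c(\gamma)\leq\Phi_c(x,y)+\min(1,h/2)$. The quantity
$$ A_c(\gamma|_{[s,t]})-\Phi_c(x,\gamma(t))+\Phi_c(x,\gamma(s)) $$
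is nonnegative, and additive under concatenation of intervals. So it never exceeds
$\min(1,h/2)$. In particular, each arc of $\gamma$ has action at most $R$. Moreover,
$$ \Phi_c^\delta(x,\gamma(t))-\Phi_c^\delta(x,\gamma(s))\leq
A_c(\gamma|_{[s,t]})+\delta(t-s), $$
and subtraction gives
\begin{equation}
\label{slow}
w(\gamma(t))-w(\gamma(s))\leq h/2+\delta(t-s)\qquad(s\leq t).
\end{equation}

For $i=0,\dots,M-1$, let $t_i$ be the first time at which $w\circ\gamma=(2i+1)h$,
and $s_i$ the last earlier time at which $w\circ\gamma=2ih$. By \eqref{slow} we have
$t_i-s_i\geq h/(2\delta)=T$. On $[s_i,t_i]$, the values of $w\circ\gamma$ lie in
$[2ih,(2i+1)h]$. These intervals are at mutual distance at least $h$. Therefore the
arcs $\gamma|_{[s_i,s_i+T]}$ are at mutual distance at least $h/(2C_0)=\epsilon$.
\end{proof}

\subsection{Random potentials}

Given $\kappa>r+2n$, let $m$ be the least positive integer with
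\begin{equation}
\label{defm}
m(\kappa-r-2n)>b\kappa,
\end{equation}
and set $M(\kappa,d):=(2d-1)(m+1)$.

\begin{prop}
\label{few}
There is a prevalent set $\cG\subset C^r(X)$ with the following property. Let
$V\in\cG$, let $\hat X\to X$ be a cover of degree $d$, let $K$ be compact, $R>0$,
and $\kappa>r+2n$ rational. Then, for all sufficiently large $k$, no class $c\in K$
admits an $(M(\kappa,d),2^{-k},2^{\kappa k},R)$--family in $\hat X$.
\end{prop}

The argument is a version, with parameters, of the isolation lemma of Mulmuley,
Vazirani and Vazirani \cite{MVV}. Random series of a similar kind were used in
ergodic optimization by Bochi and Zhang \cite{BZ}.

\begin{proof}
We may assume that $R$ is an integer and $K$ a closed ball of integer radius about
the origin. Then there are only countably many choices of $(\hat X,K,R,\kappa)$. For
each of them, let $\cB_k$ be the set of those $V$ for which some $c\in K$ admits a
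family as in the statement. It is closed by Tonelli's theorem. Let $\cG$ be the
Borel set of potentials which, for each choice, belong to only finitely many
$\cB_k$.

\medskip
\noindent\emph{The measure:} For $k\geq1$, take a maximal $2^{-k}/6$--separated
subset of $X$. It has $N_k\leq C2^{nk}$ points. Around the $l$--th point choose a
smooth function $\psi_{k,l}:X\to[0,1]$ which equals $1$ on the ball of radius
$2^{-k}/6$, is supported in the ball of radius $2^{-k}/3$, and has $C^r$--norm at
most $C2^{rk}$. Then $\sum_l\psi_{k,l}\geq1$, and the supports overlap with
multiplicity bounded independently of $k$. Put $a_k=k^{-2}2^{-rk}$ and
$$ \Psi:=\sum_{k\geq1}a_k\sum_{l=1}^{N_k}t_{k,l}\,\psi_{k,l}, $$
where the $t_{k,l}$ are independent and uniformly distributed in $[-1,1]$. The
series converges in $C^r(X)$, uniformly in the coefficients, so the law of $\Psi$
has compact support.

Fix $V_0\in C^r(X)$ and $(\hat X,K,R,\kappa)$. By the Borel--Cantelli lemma, it is
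enough to prove that the probabilities of the events $V_0+\Psi\in\cB_k$ are
summable. We fix $k$, write $T=2^{\kappa k}$ and $\psi_l=\psi_{k,l}$, and lift these
functions to $\hat X$. Below, $C$ denotes constants independent of $k$ and $\Psi$.

\medskip
\noindent\emph{Marking the curves:} Suppose that $V_0+\Psi\in\cB_k$, and consider a
corresponding family. Assign to each of its curves an index $l$ such that the
integral of $\psi_l$ along the curve is at least $T/N_k$. The support of the lifted
$\psi_l$ is covered by $d$ balls of diameter less than $2^{-k}$, so it meets at most
$d-1$ of the other curves. Join two curves by an edge if the support assigned to one
of them meets the other. Every subgraph of the resulting graph has a vertex of
degree at most $2d-2$. Hence the graph can be colored with $2d-1$ colors, and it
contains $m+1$ pairwise nonadjacent vertices. We obtain curves
$\gamma_0,\dots,\gamma_m$ of action at most $R$, and distinct indices
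$l_1,\dots,l_m$, with
\begin{equation}
\label{marked}
\int_0^T\psi_{l_j}(\gamma_j)\,dt\geq\frac{T}{N_k},\qquad
\int_0^T\psi_{l_j}(\gamma_i)\,dt=0\quad(i\neq j)
\end{equation}
for $1\leq j\leq m$ and $0\leq i\leq m$.

\medskip
\noindent\emph{Estimating the probability:} Cover $K$ by at most $CT^b$ closed
subsets of diameter at most $1/T$. Fix one of them, say $K'$, as well as the indices
$l_1,\dots,l_m$. Condition on all coefficients of $\Psi$ except
$t=(t_1,\dots,t_m)$, where $t_j=t_{k,l_j}$. Let $Z\subset[-1,1]^m$ be the set of
those $t$ for which some $c\in K'$ admits curves of action at most $R$ satisfying
\eqref{marked}. This is again a closed condition.

Take $t,t'\in Z$, with classes $c,c'$, critical values $\alpha,\alpha'$ and action
functionals $A,A'$. Let $\gamma_0,\dots,\gamma_m$ be the curves belonging to $t$.
Then
$$ A'(\gamma_i)-A(\gamma_i)=(\alpha'-\alpha)T-\int_{\gamma_i}\eta_{c'-c}
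-a_k\sum_{j=1}^m(t_j'-t_j)\int_0^T\psi_{l_j}(\gamma_i). $$
The left hand side is at least $-C$, because $A'$ is bounded below and
$A(\gamma_i)\leq R$. The integral of $\eta_{c'-c}$ is bounded, because $\gamma_i$
has length at most $CT$. Taking $i=0$ we get $(\alpha-\alpha')T\leq C$. The roles of
$t$ and $t'$ are symmetric, so $|\alpha-\alpha'|\,T\leq C$. Now take $i\geq1$. In
view of \eqref{marked},
$$ t_i'-t_i\leq\frac{CN_k}{a_kT}. $$
Thus $Z$ lies in a cube of side $CN_k/(a_kT)$. Summing over $K'$ and the indices, we
see that the probability of $V_0+\Psi\in\cB_k$ is at most
$$ CT^bN_k^m\Big(\frac{N_k}{a_kT}\Big)^m\leq
Ck^{2m}\,2^{k(b\kappa-m(\kappa-r-2n))}. $$
By \eqref{defm}, this is summable.
\end{proof}

\subsection{Proof of Theorem~\ref{holder}}

Take $\cG$ from Proposition~\ref{few} and let $V\in\cG$. Increasing $\theta$
slightly, we may assume that $\kappa:=1/\theta-1$ is rational; note that
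$\kappa>r+2n$. Put $M=M(\kappa,d)$, and let $R$ be as in Lemma~\ref{bands}. We claim
that for all large $k$ and all $c\in K$,
\begin{equation}
\label{dyadic}
0<\delta\leq2^{-k/\theta}\quad\Longrightarrow\quad
\|\Phi_c^\delta-\Phi_c\|\leq4MC_0\,2^{-k}.
\end{equation}
Otherwise Lemma~\ref{bands}, applied with $\Delta=4MC_02^{-k}$, gives a family with
$\epsilon=2^{-k}$ and $T=C_02^{-k}/\delta\geq2^{\kappa k}$. All arcs of its curves
have action at most $R$, so we may shorten them to duration $2^{\kappa k}$. This
contradicts Proposition~\ref{few}.

Choosing $k$ maximal in \eqref{dyadic}, we obtain the first estimate in \eqref{main}
for small $\delta$. Together with \eqref{compare}, it yields
$\Phi_{c'}\leq\Phi_c+C|c-c'|^\theta$ for nearby classes, and the second estimate
follows by symmetry. When $\delta$ or $|c-c'|$ is bounded away from zero, both
estimates follow from \eqref{lip}.
\hfill\qed

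\section{Dimension bounds and the graph property}
\label{appl}

\begin{proof}[Proof of Theorem~\ref{finite}]
Set $\kappa=r+2n+1$, $\theta=1/(\kappa+1)$ and $M=M(\kappa,d)$, and let $V\in\cG$.
First, every class $c$ has fewer than $M$ static classes. Indeed, $M$ distinct
static classes are at positive mutual distance, and contain arbitrarily long curves
of action at most $C_0\operatorname{diam}\hat X$. Proposition~\ref{few} rules this
out.

By \eqref{repr}, the set $\cS(K)$ is therefore contained in the image of the map
$$ (c,a_1,\dots,a_M,v_1,\dots,v_M)\mapsto\min_i\big(v_i+\Phi_c(a_i,\cdot)\big), $$
defined on $K\times\hat X^M\times[0,C_0\operatorname{diam}\hat X]^M$. This map is
$\theta$--H\"older in $c$ and Lipschitz in the other variables. Its image can thus
be covered by $C\epsilon^{-b/\theta-M(n+1)}$ balls of radius $\epsilon$. The second
formula in \eqref{repr} gives the same bound for the Peierls barriers. This proves
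the first assertion with
$$ D:=b/\theta+M(n+1)+1. $$

For the second one, let $K_i$ be the closed ball of radius $i$ in $H^1(X,\R)$.
Denote by $\mathcal{U}_i$ the set of those $V\in C^r(X)$ for which there is an
$\epsilon<1/i$ such that $\cS(K_i)$ is covered by at most $\epsilon^{-D}$ open balls
of radius $\epsilon$. Upper semicontinuity shows that $\mathcal{U}_i$ is open. It
contains $\cG$, so it is dense. Hence $\bigcap_i\mathcal{U}_i$ is residual and
prevalent. For $V$ in this intersection, each $\cS(K_i)$ has Hausdorff dimension at
most $D$, and so does their union.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{graph}]
Put $\rho=\dist(x,x')+|c-c'|^{\theta/2}$. The Aubry sets are uniformly bounded
graphs, so we may assume that $\rho$ is small and positive, and work in one chart.
Fix $o\in X$. The critical subsolutions $u=\Phi_c(o,\cdot)$ and
$u'=\Phi_{c'}(o,\cdot)$ differ by $O(\rho^2)$. For $|y-x|\leq\rho$, estimate
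\eqref{taylor} gives
\begin{align*}
u(y)-u(x)&=(p-\eta_c(x))\cdot(y-x)+O(\rho^2),\\
u'(y)-u'(x)&=(p'-\eta_{c'}(x'))\cdot(y-x)+O(\rho^2).
\end{align*}
Subtracting, we see that the two covectors on the right differ by $O(\rho)$. The
same is true for $\eta_c(x)$ and $\eta_{c'}(x')$, and therefore for $p$ and $p'$.
\end{proof}

\section{A torus with many solutions---proof of Theorem~\ref{infinite}}
\label{example}

Let $E\subset[0,1]$ be the middle--thirds Cantor set, and write
$s=\sum_jd_j(s)3^{-j}$ with $d_j(s)\in\{0,2\}$ for $s\in E$. The number $s$ will
parametrize the cohomology class. For each large $j$, we build a cell containing a
target which is cheap to reach if $d_j(s)=2$, and much more expensive if $d_j(s)=0$.

The way to the target follows a Koch curve of dimension close to $2$. Moving along
it slowly costs almost nothing, but shortcuts are expensive. If $d_j(s)=0$, there is
an exponentially small price per unit of time, which makes slow motion expensive as
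well. The use of such curves goes back to Whitney \cite{W} and, for Lagrangians of
finite smoothness, to Mather \cite{M2}; see also \cite{FFR}. To obtain $C^\infty$
data, we do not put the curve into the potential. It is generated instead by a
vector field which performs one step after another under the control of a clock, a
device familiar from the simulation of maps by flows \cite{Br}.

Throughout this section $j$ is large, and $C$ denotes constants independent of $j$
and $s$.

\subsection{A Koch curve}

Put $\varphi=\frac\pi4-\frac1{10j}$ and $v=\frac12(1+i\tan\varphi)\in\C$, so that
$1/4<|v|^2<1/2$. Let $\Theta$ be the triangle with vertices $0,1,v$. The
similarities
$$ f_0(z)=v\bar z,\qquad f_1(z)=v+\bar v\bar z $$
map $\Theta$ onto the triangles with vertices $0,v,|v|^2$ and $v,1,1-|v|^2$. These
lie in $\Theta\cap\{\re z\leq1/2\}$ and $\Theta\cap\{\re z\geq1/2\}$, respectively.
They meet only at $v$, where they are separated by the angle $\pi-4\varphi=2/(5j)$.

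Let $\zeta:[0,1]\to\Theta$ be the continuous curve from $0$ to $1$ determined by
$\zeta((t+d)/2)=f_d(\zeta(t))$ for $d=0,1$. The following is a classical estimate
(cf.\ \cite{As}), in which we have to keep track of the constant.

\begin{lemma}
\label{koch}
For all $t,t'\in[0,1]$,
$$ |t-t'|\leq Cj^2\big(|\zeta(t)-\zeta(t')|^2+9^{-j}\big). $$
\end{lemma}

\begin{proof}
Define $\nu$ by $|v|^\nu=1/2$; then $0<2-\nu\leq C/j$. We have $|\zeta(t)|\geq1/2$
for $t\geq1/2$, and self--similarity gives $t\leq(2|\zeta(t)|)^\nu$ for all $t$. By
symmetry, $1-t\leq(2|\zeta(t)-1|)^\nu$. Applying $f_1$ to the first inequality and
$f_0$ to the second, we get
$$ |t-1/2|\leq(2|\zeta(t)-v|)^\nu. $$
If $t\leq1/2\leq t'$, the angle at $v$ guarantees that
$$ |\zeta(t)-\zeta(t')|\geq\sin\frac{2}{5j}\cdot
\max\big(|\zeta(t)-v|,|\zeta(t')-v|\big). $$
Hence $|t-t'|\leq Cj^2|\zeta(t)-\zeta(t')|^\nu$ for such pairs. Both sides are
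halved under $f_0$ and $f_1$, so the inequality holds for all pairs. It remains to
note that $\rho^\nu\leq3^{j(2-\nu)}(\rho^2+9^{-j})$ for every $\rho\geq0$.
\end{proof}

We call the four maps $f_d\circ f_{d'}$ the \emph{Koch maps}. They are complex
affine contractions of ratio $|v|^2$. The images of $[0,1]$ under all compositions
of $2j$ Koch maps form a polygon $\Pi_j$ from $0$ to $1$. Its vertices lie on
$\zeta$, and it has $16^j$ edges of length at most $4^{-j}$. Except for the initial
point, it is contained in $\{\re z>0\}$.

Similarly, apply to $[0,1]$ first the map $y\mapsto(y+2)/3$, and then any $j-1$ of
the \emph{Cantor maps} $y\mapsto y/3$, $y\mapsto(y+2)/3$. Let $E_j$ be the union of
the resulting intervals. For $s\in E$,
\begin{equation}
\label{digit}
s\in E_j\ \text{ if }d_j(s)=2,\qquad
\dist(s,E_j)\geq3^{-j}\ \text{ if }d_j(s)=0.
\end{equation}

\subsection{The model cell}

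Set $P=12j+10$. We use coordinates $q=(x,y,\sigma)\in\C\times\C\times\R=\R^5$, and a
clock $\tau\in\R/P\Z$. The intervals $k\leq\tau\leq k+1$ are called \emph{slots}. To
the $k$--th slot we attach a vector field $F_k(q)$ with vanishing $x$--component,
and a penalty $w_k(q,s)\geq0$. Components and penalties which are not mentioned are
zero.

A \emph{gate} consists of four consecutive slots, with the vector fields
$$ \dot\sigma=-3j\sigma,\qquad \dot\sigma=3j\sigma,\qquad
\dot y=\ell(\sigma)y,\qquad \dot y=\mu(\sigma). $$
There are two kinds of gates.
\begin{enumerate}
\item In a \emph{reset gate}, $\ell=-3j$ and $\mu=\sin^2\pi\sigma$.
\item A \emph{choice gate} is specified by four affine contractions
$y\mapsto e^{\ell_i}y+\mu_i$, $i=0,\dots,3$, with repetitions allowed. The complex
valued functions $\ell,\mu$ are smooth, $4$--periodic, and equal to $\ell_i,\mu_i$
on $[i-\frac14,i+\frac14]$. The third slot carries the penalty $\sin^2\pi\sigma$.
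\end{enumerate}
The $P$ slots are filled, in this order, by
\begin{itemize}
\item a reset gate, $2j$ choice gates offering the Koch maps, and one \emph{test
slot} with penalty $|x-y|^2$;
\item a reset gate, a choice gate offering only $y\mapsto(y+2)/3$, then $j-1$ choice
gates offering both Cantor maps, and one test slot with penalty $|s-y|^2$.
\end{itemize}

Next, fix three smooth nonnegative functions independent of $j$. The function
$\beta(\tau)$ is $1$--periodic with mean value $1$, vanishes within distance $1/10$
of $\Z$, and is at least $1$ on $[1/3,2/3]$. The function $\omega(q)$ vanishes for
$|q|\leq4$ and equals $1$ for $|q|\geq5$. The cut--off function $\chi(q)\leq1$ is
positive precisely on $\{\re x>0,\ |q|<7\}$, and equals $1$ on
$$ Q:=\{\re x\geq1/10,\ |q|\leq6\}. $$
For $\tau$ in the $k$--th slot, define
\begin{align*}
Y^j&:=\chi(q)\big(\partial_\tau+\beta(\tau)F_k(q)\big),\\
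W_s^j&:=\chi(q)\big(\beta(\tau)w_k(q,s)+\omega(q)+e^{-6j}\big).
\end{align*}
These are smooth, and $W_s^j$ is a quadratic polynomial in $s$. The numbers
$\ell_i,\mu_i$ can be taken bounded independently of $j$. So we can arrange that the
derivatives of any given order of $Y^j$, and of the coefficients of $W_s^j$, are
$O(j)$.

The \emph{cell} is the open set $G=\{\chi>0\}\times\R/P\Z$, and the \emph{target} is
$B=\{x=1,\ |q|\leq4\}\times\R/P\Z$. The \emph{cost} of a curve $\gamma=(q,\tau)$ is
$$ \cE(\gamma):=\int\Big(\tfrac12|\dot\gamma-Y^j(\gamma)|^2+W_s^j(\gamma)\Big)dt. $$

\subsection{The cost of reaching the target}

\begin{prop}
\label{cheap}
If $s\in E$ and $d_j(s)=2$, there is a curve in $\overline G$ from $\partial G$ to
$B$ of cost at most $e^{-j}$.
\end{prop}

\begin{proof}
Our curve starts at $q=0$, $\tau=0$. It satisfies $\dot\tau=\chi(q)$ throughout, and
follows $Y^j$ except during certain \emph{pushes}. A push starts when $\tau$ is an
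integer, lasts for the time $1/10$, and moves $q$ at constant speed by a vector
$\xi$. Since $\beta(\tau)=0$ meanwhile, it contributes $5|\xi|^2$ to the first term
of the cost. The second term equals $\int(\beta w_k+\omega+e^{-6j})\,d\tau$.

Divide each edge of $\Pi_j$ into $4^j$ equal parts. We obtain points
$0=x_0,x_1,\dots,x_N=1$ with $N=64^j$, $|x_i-x_{i-1}|\leq16^{-j}$, and $\re x_i>0$
for $i\geq1$. For $i=1,\dots,N$, we push $x$ from $x_{i-1}$ to $x_i$, and let the
clock complete one turn as follows.

Suppose that $\sigma\in[0,3]$ at the beginning of a gate. The first slot multiplies
$\sigma$ by $e^{-3j}$, and the second one by $e^{3j}$. So a push of size at most
$3e^{-3j}$ at the start of the second slot lets us prescribe any value
$\sigma\in[0,3]$ for the third and fourth slots. In a choice gate we take an
integer, and thereby apply to $y$ any of the maps on offer without penalty. In a
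reset gate we can replace $y$ by $e^{-3j}y+\mu$ for any $\mu\in[0,1]$.

At the end of each gate, $y$ is then within $2e^{-3j}$ of $\Theta$. In the third
slot $|y|$ decreases, and in the fourth $y$ moves along a segment. Thus $|y|\leq2$
at all times, and $|q|^2\leq1+4+9<16$. It follows that $\omega=0$ along the curve,
and that $\chi$ is bounded away from zero while $x=x_i$, so that the turn is indeed
completed.

Since $x_i\in\Pi_j$ and $s\in E_j$, the choices can be made so that
$|x_i-y|\leq2e^{-3j}$ in the first test slot and $|s-y|\leq2e^{-3j}$ in the second.
The curve ends in $B$, and its cost is at most
$$ 64^j\big(5\cdot256^{-j}+Cje^{-6j}\big), $$
which is less than $e^{-j}$ for large $j$.
\end{proof}

\begin{prop}
\label{dear}
If $s\in E$ and $d_j(s)=0$, every curve in $\overline G$ from $\partial G$ to $B$
has cost at least $j^{-9}$.
\end{prop}

\begin{proof}
Assume that such a curve $\gamma$ has cost $\cE<j^{-9}$. Passing to a final arc, we
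may suppose that $q$ starts on $\partial Q$ and stays in $Q$, where $\chi=1$. Write
$\xi=\dot\gamma-Y^j(\gamma)$, so that $\int|\xi|^2\leq2\cE$.

\medskip
\noindent\emph{The starting point:} If $\gamma$ started on $\{|q|=6\}$, it would
cross the shell $\{5\leq|q|\leq6\}$. There $W_s^j\geq1$, so the crossing takes a
time $T\leq\cE$. This leads to $1\leq CjT+\sqrt{2T\cE}\leq Cj\cE$, which is false.
Hence $\gamma$ starts with $\re x=1/10$.

As $\dot x$ is a component of $\xi$, the duration $T$ of $\gamma$ satisfies
$(9/10)^2\leq2T\cE$; in particular, $T\geq3P$. Divide the time interval into
consecutive intervals $I_1,\dots,I_N$ with lengths between $3P$ and $6P$. Let
$\cE_i$ be the cost of $\gamma|_{I_i}$, and put
$$ \epsilon_i:=j^3\sqrt{\cE_i}\leq j^{-3/2}. $$

\medskip
\noindent\emph{One turn of the clock:} Fix $i$. We have
$\int_{I_i}|\xi|\leq C\sqrt{j\cE_i}$, so $x$ varies by at most $\epsilon_i$ on
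$I_i$. For the same reason, the clock passes through $0$ during the first $2P$ units
of time in $I_i$. Take such a moment as the origin of time. Then $[0,P]\subset I_i$,
and $|\tau(t)-t|\leq C\sqrt{j\cE_i}$ on $[0,P]$. The field $\beta(\tau)F_k(q)$ is
$Cj$--Lipschitz in $\tau$ on $Q$. Therefore
\begin{equation}
\label{ode}
\dot q=\beta(t)F_{\lfloor t\rfloor}(q)+\xi',\qquad
\int_0^P|\xi'|\,dt\leq Cj^{5/2}\sqrt{\cE_i}\leq\epsilon_i.
\end{equation}
From now on, slots refer to the time $t$. For $t\in[k+\frac25,k+\frac35]$ we have
$\tau(t)\in[k+\frac13,k+\frac23]$, so $W_s^j\geq w_k$ there. Hence each slot
contains a moment at which
\begin{equation}
\label{penalty}
w_k(q,s)\leq5\cE_i\leq\epsilon_i^2.
\end{equation}

Consider a choice gate. By \eqref{ode} and \eqref{penalty}, $\sigma$ stays within
$2\epsilon_i<1/4$ of one integer during the third and fourth slots. So
$\ell(\sigma)$ and $\mu(\sigma)$ are constant there, with $\re\ell<0$. Variation of
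constants shows that the gate applies to $y$ one of the maps on offer, up to an
error not exceeding the integral of $|\xi'|$ over the gate. In a reset gate,
$\int\beta(t)\sin^2\pi\sigma(t)\,dt$ over the fourth slot lies in $[0,1]$ whatever
$\sigma$ does. Up to the same kind of error, such a gate brings $y$ within
$6e^{-3j}$ of $[0,1]$.

All maps on offer are contractions, so the errors at most add up. We conclude that
$y$ is within $6e^{-3j}+\epsilon_i$ of $\Pi_j$ throughout the first test slot, and
within the same distance of $E_j$ throughout the second. For the second test,
\eqref{penalty} and \eqref{digit} give $3^{-j}\leq6e^{-3j}+2\epsilon_i$, whence
\begin{equation}
\label{toll}
3^{-j}\leq3\epsilon_i.
\end{equation}
For the first test, \eqref{penalty} provides a parameter $t_i\in[0,1]$ with
\begin{equation}
\label{near}
|x-\zeta(t_i)|\leq3\epsilon_i+6e^{-3j}+4^{-j}\leq4\epsilon_i\quad\text{on }I_i,
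\end{equation}
where the last step uses \eqref{toll}.

\medskip
\noindent\emph{Summation:} By \eqref{near} we have $\re\zeta(t_1)<1/2$, so
$t_1<1/2$. Put $t_{N+1}=1$ and $\epsilon_{N+1}=0$. Consecutive intervals share an
endpoint, and $\gamma$ ends with $x=1$. Thus
$|\zeta(t_{i+1})-\zeta(t_i)|\leq4\epsilon_i+4\epsilon_{i+1}$ for $1\leq i\leq N$.
Now Lemma~\ref{koch} and \eqref{toll} imply
$$ \frac12\leq\sum_{i=1}^N|t_{i+1}-t_i|\leq Cj^2\sum_{i=1}^N\epsilon_i^2
\leq Cj^8\cE\leq\frac Cj. $$
For large $j$, this is a contradiction.
\end{proof}

\subsection{Assembling the cells}

Embed $\{|q|<8\}\times\R/P\Z$ into $\T^6=\R^6/\Z^6$ by
$$ \iota_j(q,\tau):=z_j+\frac1{100j^2}\Big((10+q_1)\cos\frac{2\pi\tau}P,\
(10+q_1)\sin\frac{2\pi\tau}P,\ q_2,\dots,q_5\Big), $$
where $z_j=(1/j,0,\dots,0)$ and $q_1,\dots,q_5$ are the real coordinates of $q$. The
images lie in pairwise disjoint closed balls, and
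$C^{-1}j^{-3}|\xi|\leq|d\iota_j\,\xi|\leq|\xi|$. Fix a large $j_0$, put
$\lambda_j=e^{-\sqrt j}$, and define
$$ Y:=\sum_{j\geq j_0}\lambda_j(\iota_j)_*Y^j,\qquad
W_s:=\sum_{j\geq j_0}\lambda_j^2\,W_s^j\circ\iota_j^{-1}, $$
each term being extended by zero. Any given $C^k$--norm of the $j$--th term is at
most $\lambda_j$ times a power of $j$. So $Y$ and the coefficients of $W_s$ are
smooth, and tend to zero in $C^\infty$ as $j_0\to\infty$.

Let $\Omega\subset\T^6$ be the complement of the union of the cells $\iota_j(G)$.
Then $Y$ and $W_s$ vanish on $\Omega$, and $W_s>0$ elsewhere. Removing from $\T^6$
the closed cells and the point $0$, we get an open dense subset $\Omega'$ of
$\Omega$. Each closed cell is a product of a convex body and a circle, sitting in
its own ball. Hence $\Omega'$ is connected, and so is its preimage in $\R^6$.

For $z\in\T^6$, let $U_s(z)$ be the infimum of
$\int(\frac12|\dot\gamma-Y|^2+W_s)\,dt$ over all curves from $\Omega$ to $z$. This
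is the largest Lipschitz function which vanishes on $\Omega$ and satisfies
\begin{equation}
\label{reduced}
\tfrac12|dU|^2+dU\cdot Y-W_s\leq0\quad\text{almost everywhere.}
\end{equation}
If $\gamma$ is a curve in the model cell, the above integral along
$t\mapsto\iota_j(\gamma(\lambda_jt))$ lies between $\lambda_jj^{-7}\cE(\gamma)$ and
$\cE(\gamma)$. Every curve from $\Omega$ to $\iota_j(B)$ has a final arc in the
closed $j$--th cell which starts on its boundary. For $s\in E$ and $j\geq j_0$,
Propositions~\ref{cheap} and~\ref{dear} therefore give
\begin{equation}
\label{read}
\min_{\iota_j(B)}U_s\leq e^{-j}\ \text{ if }d_j(s)=2,\qquad
\min_{\iota_j(B)}U_s\geq j^{-16}e^{-\sqrt j}\ \text{ if }d_j(s)=0.
\end{equation}

\subsection{The metric}

Write $\T^n=\T^6\times\T^{n-6}$, with momenta $p\in\R^6$ and $I\in\R^{n-6}$. Since
$W_s$ is quadratic in $s$, the expression
$$ H:=\tfrac12\big(|p|^2+|I|^2\big)+I_1\,p\cdot Y(z)-I_1^2\,W_{I_2/I_1}(z) $$
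is a quadratic form in $(p,I)$. For large $j_0$, it is the Hamiltonian of a smooth
Riemannian metric in the prescribed neighborhood of the flat one. Consider the
constant 1--forms
$$ c_s:\quad p=0,\quad I=J_s\,(1,s,0,\dots,0),\qquad J_s:=(1+s^2)^{-1/2}. $$
Let $K$ be the set of those $c_s$ for which $s\in E$ and $d_j(s)=0$ for all $j<j_0$.
It is a Cantor set of Hausdorff dimension $\log2/\log3$.

We now determine the weak KAM solutions of $c=c_s$. The function $u=0$ satisfies
$H(c+du)=\frac12-J_s^2W_s\leq\frac12$, so $\alpha(c)\leq1/2$. Over
$\Omega\times\T^{n-6}$ the metric is flat, and
$$ L(\dot\gamma)-c\cdot\dot\gamma+\tfrac12=\tfrac12|\dot\gamma-c|^2. $$
Any two points of $\Omega'\times\T^{n-6}$ can be joined inside this set, in any
given time $T$, by a curve with $|\dot\gamma-c|=O(1/T)$. Indeed, we traverse a fixed
path in $\Omega'$, and correct the linear motion in $\T^{n-6}$ by a bounded
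displacement. The integral of $\frac12|\dot\gamma-c|^2$ is $O(1/T)$. Since actions
are bounded below, this forces $\alpha(c)=1/2$. Then $u=0$ is a critical
subsolution, so $\Phi_c\geq0$, and by continuity $\Phi_c$ vanishes on all pairs of
points of $\Omega\times\T^{n-6}$.

Outside that set the subsolution $u=0$ is strict, so
$\cA_c\subset\Omega\times\T^{n-6}$ by \eqref{taylor}. Consequently there is just one
static class; the same argument works on every finite cover. By \eqref{repr}, the
only normalized solution is $u_c=\Phi_c(o,\cdot)$, where $o$ is any point of
$\Omega\times\T^{n-6}$. It is the largest critical subsolution vanishing on
$\Omega\times\T^{n-6}$, and is therefore invariant under translations in $\T^{n-6}$.
A function $J_sU(z)$ is a critical subsolution exactly when $U$ satisfies
\eqref{reduced}. We conclude that
$$ u_{c_s}=J_sU_s. $$

Finally, let $c=c_s$ and $c'=c_{s'}$ be distinct points of $K$, and let $j\geq j_0$
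be the first place at which the digits of $s$ and $s'$ differ. Then
$|c-c'|\leq|s-s'|\leq3^{1-j}\leq e^{-j}$. On the other hand, $1/2\leq J_s\leq1$ and
\eqref{read} yield
$$ \|u_c-u_{c'}\|\geq\tfrac12j^{-16}e^{-\sqrt j}-e^{-j}\geq e^{-2\sqrt j}. $$
This is \eqref{apart}. It implies that, for every $N$, there is a constant $C_N$
with $|c-c'|\leq C_N\|u_c-u_{c'}\|^N$ on $K$. Hence the Hausdorff dimension of
$\cS(K)$ is at least $N\log2/\log3$ for every $N$, and Theorem~\ref{infinite} is
proved.
\hfill\qed

\section{Smooth potentials and intermediate dimensions}

Our results leave two borderline cases undecided. The first concerns smoothness. The
exponent in Theorem~\ref{holder} tends to zero as $r\to\infty$, because a potential
of bounded $C^r$--norm may distinguish curves at distance $\epsilon$ only by an
amount of order $\epsilon^r$. For this reason, the proof gives nothing for
$r=\infty$.

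\begin{que}
Let $H$ be smooth. Does the set of weak KAM solutions have finite Hausdorff
dimension for a generic potential in $C^\infty(X)$?
\end{que}

The second concerns the number of degrees of freedom. Of the eight dimensions in
Theorem~\ref{infinite}, two carry the Koch curve, four serve to generate it, and two
turn the parameter into a cohomology class on a fixed energy level. We have no
reason to believe that this count is optimal.

\begin{que}
What is the least $n$ for which the elementary weak KAM solutions of a smooth
Riemannian metric on $\T^n$ can form a set of infinite Hausdorff dimension?
\end{que}

By \cite{CX} and Theorem~\ref{infinite}, it lies between $3$ and $8$.

\end{document}
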